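\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\Pr}{{\mathbb P}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\isSAT}{\ \text{\rm is SAT}}
\newcommand{\cM}{{\mathcal M}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Scaling Function of the 2-SAT Transition]
{The Scaling Function and the Supercritical Tail\\ of the 2-SAT Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_{n,m}$ be a uniformly random 2-SAT formula with $n$ variables and
$m$ clauses. We determine the probability that $F_{n,m}$ is satisfiable,
up to a factor $1+o(1)$, for every $m$. Inside the scaling window, where
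$m=n+\lambda n^{2/3}$, we show that this probability converges to an
entire function $P(\lambda)$, which we give as a geometrically convergent
series of Airy-type integrals. Above the window we find both the
exponential rate and the prefactor. The rate is the one predicted by the
replica method, at every density $m/n>1$. In particular,
\[
P(\lambda)\sim\frac1{\sqrt3}\exp\Big(-\frac4{27}\lambda^3\Big)
\qquad\text{as }\lambda\to\infty .
\]
The proof expresses the indicator of satisfiability as an Euler
characteristic, and its expectation as a single contour integral.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A phase transition in a large random structure is usually understood in
three stages. One locates the critical point, one finds the width of the
window in which the transition takes place, and one determines the
\emph{scaling function}, that is, the limiting shape of the transition
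inside this window. All three stages have been completed for the
appearance of complex components in random graphs (\cite{Bri89},
\cite{JKLP93}) and in random digraphs \cite{DPRRW24}. For random 2-SAT
only the first two have been. In this paper we carry out the third, and
we follow the probability of satisfiability through the whole
supercritical phase.

Consider $n$ Boolean variables and their $2n$ literals. A clause is the
disjunction of two literals of different variables, so there are
$N=4\binom n2$ clauses. Let $F_{n,m}$ be the conjunction of a uniformly
random set of $m$ of them. We write ``$F$ is SAT'' if $F$ is satisfiable,
and we set
\[
m=\alpha n=(1+\lambda_nn^{-1/3})\,n .
\]
The critical point $\alpha=1$ was found by Chv\'atal and Reed
\cite{CR92}, Goerdt \cite{Goe96} and Fernandez de la Vega \cite{Fer92}.
Bollob\'as, Borgs, Chayes, Kim and Wilson \cite{BBCKW01} found the width
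of the window. They proved that, for some constants
$\varepsilon_0,\lambda_0>0$,
\begin{equation}\label{old}
\Pr(F_{n,m}\isSAT)=
\begin{cases}
1-\Theta(|\lambda_n|^{-3})&\text{if }-\varepsilon_0n^{1/3}\le\lambda_n\le-\lambda_0,\\
\Theta(1)&\text{if }|\lambda_n|\le\lambda_0,\\
\exp(-\Theta(\lambda_n^3))&\text{if }\lambda_0\le\lambda_n\le\varepsilon_0n^{1/3}.
\end{cases}
\end{equation}

The first line of \eqref{old} has since been made sharp. Kim
\cite{Kim08} and Dovgal \cite{Dov19} showed that the probability is
$1-(1+o(1))/(16|\lambda_n|^3)$ when $\lambda_n\to-\infty$ and
$\lambda_n=o(n^{1/3})$. Kim also extended the third line to all bounded
densities, again with unspecified constants in the exponent. To our
knowledge, all sharper information on the second and third lines has been
non-rigorous. Dovgal, de Panafieu and Ravelomanana \cite{DPR23} found an
exact generating function for satisfiable formulae. By extrapolating its
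coefficients they predicted the limit $0.90622396067$ at $\lambda_n=0$,
and they raised the problem of finding the limiting curve, which they
expected to involve generalized Airy functions. For fixed densities above
the threshold, Altarelli, Monasson and Zamponi \cite{AMZ07} used the
replica method to predict the exponential rate of the probability of
satisfiability in $k$-SAT, with a view to large $\alpha$.

To state our results we need three functions. Define rational numbers
$\eta_r$ by $\eta_0=1$ and
\begin{equation}\label{rec}
\sum_{r+j=R}\eta_r\sum_{k=0}^j(-1)^k\binom{1-3r}{k}
\frac{(3j-k)!}{j!\,(j-k)!\,2^{2j-k}}=0\qquad(R\ge1),
\end{equation}
so that $\eta_1=-\frac12$, $\eta_2=-2$ and $\eta_3=-\frac{175}8$. Define
$\beta_r$ by the formal identity
\[
\sum_{r\ge0}\beta_rX^r=\Big(\sum_{r\ge0}\eta_rX^r\Big)^{1/2}
=1-\frac14X-\frac{33}{32}X^2-\frac{1433}{128}X^3-\cdots .
\]
The scaling function is
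\begin{equation}\label{defP}
P(\lambda)=\frac1{i\sqrt\pi}\sum_{r\ge0}\frac{\beta_r}{2^r}
\int_{b-i\infty}^{b+i\infty}(2s-\lambda)^{1/2-3r}\,e^{s^3-\lambda s^2}\,ds ,
\end{equation}
where $b\ge1+|\lambda|$ is arbitrary and the power takes its principal
value. For $\alpha>1$, let $\rho\in(0,\frac12)$, $v$ and $y$ be the unique
solution (see Appendix~\ref{app:m}) of
\begin{equation}\label{defrho}
v=\log\frac{1-\rho}{1-2\rho}=\frac{\alpha\rho}{1-\rho^2},
\qquad y=\frac v{e^v-1},
\end{equation}
and put
\begin{align*}
\Psi(\alpha)&=2(1-\rho)\log(1-\rho)-(1-2\rho)\log(1-2\rho)-\alpha\log(1-\rho^2),\\
A(\alpha)&=\sqrt{\frac{(1+\rho)(1-y)}{1+\rho-(1+\rho^2)y}}\;
\exp\Big(\frac{\rho y}2-\frac{\alpha\rho v}4\Big).
\end{align*}
A satisfiable formula has at most $3N/4$ clauses, so the following theorem
covers every $m$ for which the probability is not zero.

\begin{theorem}\label{main}
Let $n\to\infty$ and $0\le m=m(n)\le 3N/4$. Then
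\[
\Pr(F_{n,m}\isSAT)\sim
\begin{cases}
P(\lambda_n)&\text{if $\lambda_n$ is bounded above},\\[3pt]
A(\alpha)\,e^{-n\Psi(\alpha)}&\text{if $\lambda_n\to\infty$ and $m\le4n\log n$},\\[3pt]
2^n\binom{3N/4}m\big/\binom Nm&\text{if $m\ge4n\log n$}.
\end{cases}
\]
\end{theorem}

The third line is elementary and is included to complete the range. When
$\lambda_n\to-\infty$, the first line says only that the probability tends
to one; the rate there is the one in \cite{Kim08} and \cite{Dov19}.

As $\varepsilon\downarrow0$ we have $A(1+\varepsilon)\to1/\sqrt3$ and
$\Psi(1+\varepsilon)=\frac4{27}\varepsilon^3+O(\varepsilon^4)$. Thus the
exponent in the last line of \eqref{old} is
$-(\frac4{27}+o(1))\lambda_n^3$ for $1\ll\lambda_n\ll n^{1/3}$, and
\begin{equation}\label{barely}
\Pr(F_{n,m}\isSAT)\sim\frac1{\sqrt3}\,e^{-4\lambda_n^3/27}
\qquad\text{for }1\ll\lambda_n\ll n^{1/12}.
\end{equation}
The theorem also locates the ends of the window.

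\begin{corollary}\label{cor}
The function $P$ is entire. On the real line it decreases strictly from
$1$ to $0$, and $P(\lambda)\sim3^{-1/2}e^{-4\lambda^3/27}$ as
$\lambda\to\infty$. For fixed $0<\delta<1$, the least $m$ with
$\Pr(F_{n,m}\isSAT)\le\delta$ is $n+(P^{-1}(\delta)+o(1))n^{2/3}$. At the
critical point,
\begin{equation}\label{P0}
\lim_{n\to\infty}\Pr(F_{n,n}\isSAT)
=\frac{2\sqrt{2\pi}}3\sum_{r\ge0}\frac{\beta_r}{16^r\,\Gamma(r+\frac12)} .
\end{equation}
\end{corollary}

\begin{remark}
The first six partial sums of \eqref{P0} are $0.9428$, $0.9133$,
$0.9083$, $0.9069$, $0.9065$ and $0.9063$, in line with the prediction of
\cite{DPR23}. The rate $-\Psi(\alpha)$ is exactly the replica symmetric
expression of \cite{AMZ07} for $k=2$. That expression is therefore correct
all the way down to the threshold.
\end{remark}

Our starting point is an identity equivalent to the enumeration formula of
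\cite{DPR23}. As it stands, this identity is an alternating sum with
exponential cancellation, built from the square root of a divergent
series. We show that a Gaussian transform performs the cancellation
exactly, and leaves an integral that is well behaved on vertical lines. We
then expand by excess, as is done for random graphs in \cite{JKLP93}. The
main work is to control this expansion uniformly at all densities, which
we do by giving each term its own line of integration.

The paper is arranged as follows. Section~\ref{sec:euler} derives the
integral. In Section~\ref{sec:strat} we state the version of
Theorem~\ref{main} for independent clauses, together with two technical
estimates, and describe the heuristics. Section~\ref{sec:sat} deduces this
version from the two estimates, which are proved in
Sections~\ref{sec:mach} and~\ref{sec:tail}. Appendix~\ref{app:m} passes to
a fixed number of clauses and proves Theorem~\ref{main} and
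Corollary~\ref{cor}. Appendix~\ref{app:rec} explains the recurrence
\eqref{rec}.

\section{An Integral Representation for 2-SAT}\label{sec:euler}

The digraph $D_F$ of a formula $F$ has the literals as vertices, and has
the arcs $\overline x\to y$ and $\overline y\to x$ for each clause
$x\vee y$. A set of literals is \emph{strictly distinct} if it contains at
most one literal of each variable, and \emph{closed} if no arc leaves it.
We identify an assignment with its set of true literals. It satisfies $F$
if and only if it is closed. A \emph{source component} of a digraph is a
strong component which no arc enters. Every nonempty digraph has one.

\begin{definition}
A \emph{face} of $F$ is a closed, strictly distinct set $T$ such that
$D_F-(T\cup\overline T)$ is a disjoint union of strongly connected
digraphs, each with a strictly distinct vertex set. These digraphs come in
pairs $\{X,\overline X\}$, and $\dim T$ denotes the number of pairs.
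\end{definition}

Faces correspond to the cubes of a complex whose vertices are the
satisfying assignments. The next lemma computes its Euler characteristic.

\begin{lemma}\label{euler}
The sum of $(-1)^{\dim T}$ over all faces $T$ of $F$ is $1$ if $F$ is
satisfiable, and $0$ otherwise.
\end{lemma}

\begin{proof}
If $T$ is a face then no arc enters $\overline T$, so adding one member of
each pair to $T$ gives a satisfying assignment. Hence an unsatisfiable
formula has no faces.

Otherwise, fix a satisfying assignment $U_0$. Given a face $T$, exactly one
member of each pair is disjoint from the closed set $U_0$. Let
$\mathcal X$ be the set of these members, and let
$U=T\cup\bigcup\mathcal X$. Then $U$ is a satisfying assignment, and
$\mathcal X$ is a set of source components of the digraph induced on
$U\setminus U_0$.

Conversely, let $(U,\mathcal X)$ have these two properties, and put
$T=U\setminus\bigcup\mathcal X$. Since $U_0$ is closed, no
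$X\in\mathcal X$ receives an arc from $U\setminus X$. So $T$ is closed,
and no arc joins two members of $\mathcal X$, or two of their negations.
Also, no arc joins $X\subset U\setminus U_0$ and
$\overline{X'}\subset U_0\setminus U$ in either direction, because $U$ and
$U_0$ are both closed. Thus $T$ is a face of dimension $|\mathcal X|$, and
the two constructions are mutually inverse.

For fixed $U$, the sum of $(-1)^{|\mathcal X|}$ vanishes unless
$U\setminus U_0$ has no source component. This happens only for $U=U_0$,
and then the sum is $1$.
\end{proof}

Let $F_{n,p}$ contain each clause independently with probability $p$. We
use the parameters
\[
\omega=-\log(1-p),\qquad w=\frac p{1-p}=e^\omega-1,\qquad\mu=2n\omega,
\]
and write $P_n(\mu)=\Pr(F_{n,p}\isSAT)$.

Give a labelled digraph with $\ell$ arcs the weight $w^\ell$. Loops and
repeated arcs are forbidden, but cycles of length two are allowed. The
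\emph{excess} of a digraph is its number of arcs minus its number of
vertices. Let $W_r$ be the exponential generating function, by vertices,
of the strongly connected digraphs of excess $r\ge1$. The other strongly
connected digraphs are single vertices and cycles. So the weighted
exponential generating function of all of them is
\[
\mathcal S(z)=z+\log\frac1{1-y}-y+\sum_{r\ge1}w^rW_r(y),\qquad y=wz .
\]
As formal series, we therefore have
$e^{-\mathcal S(z)/2}=e^{-z/2}\gamma(y)\sum_ka_ky^k$, where
\[
\gamma(y)=e^{y/2}\sqrt{1-y}=\sum_{j\ge0}\gamma_jy^j,\qquad
\sum_{k\ge0}a_ky^k=\exp\Big(-\frac12\sum_{r\ge1}w^rW_r(y)\Big).
\]
Writing $(n)_k=n(n-1)\cdots(n-k+1)$, we define
\[
g(v)=\frac{v^2}\mu-v+\log(2-e^{-v}),\quad
Y(v)=\frac{2nw}{2e^v-1},\quad
R_k(y)=\sum_{j=0}^{n-k}\frac{(n-k)_j}{n^j}\gamma_jy^j,
\]
and, for $0\le k\le n$ and $u>0$,
\begin{equation}\label{defJ}
J_k=\frac{(n)_k}{n^k}\,\frac1{i\sqrt{2\pi\omega}}\int_{u-i\infty}^{u+i\infty}
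e^{ng(v)+3v/2}\,Y(v)^kR_k(Y(v))\,dv .
\end{equation}
The integrand is $e^{v^2/(2\omega)}$ times a finite sum of exponentials in
$v$, so $J_k$ does not depend on $u$.

\begin{lemma}\label{exact}
For all $n\ge1$ and $0<p<1$,
\[
P_n(\mu)=e^{-\omega(n-9/8)}\sum_{k=0}^na_kJ_k .
\]
\end{lemma}

\begin{proof}
Take expectations in Lemma~\ref{euler}. There are $\binom nj2^{n-j}$
strictly distinct sets $T$ of size $n-j$. Such a set is closed when
$\binom{n-j}2+2j(n-j)$ specified clauses are absent. The other condition
for a face concerns only the $2j(j-1)$ clauses on the remaining $j$
variables. A pair $\{X,\overline X\}$ on $\ell$ given variables is
specified by one of $2^{\ell-1}$ sign patterns and a strongly connected
digraph on $X$, with one clause for each arc. Pairs thus have generating
function $\mathcal S(2z)/2$, and signed sets of pairs have generating
function $e^{-\mathcal S(2z)/2}$. Hence
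\begin{equation}\label{DPR}
P_n(\mu)=2^nn!\sum_{j=0}^n\frac{e^{-\omega E_j}}{(n-j)!}\,[z^j]e^{-\mathcal S(z)/2},
\end{equation}
where
\[
E_j=\binom{n-j}2+2j(n-j)+2j(j-1)=\frac12\Big(n+j-\frac32\Big)^2+n-\frac98 .
\]
Equation \eqref{DPR} is a form of the enumeration formula of
\cite{DPR23}. Into it we insert
\[
e^{-\omega t^2/2}=\frac1{i\sqrt{2\pi\omega}}\int_{u-i\infty}^{u+i\infty}
e^{v^2/(2\omega)-tv}\,dv,\qquad t=2n-\tfrac32-(n-j).
\]
Under the integral, the sum over $j$ becomes
\[
2^nn!\,[z^n]\,e^{ze^v-\mathcal S(z)/2}
=(2e^v-1)^n\sum_{k+j\le n}a_k\gamma_j\frac{(n)_{k+j}}{n^{k+j}}Y(v)^{k+j}.
\]
Since $e^{v^2/(2\omega)-2nv}(2e^v-1)^n=e^{ng(v)}$, the lemma follows.
\end{proof}

\section{Strategy of the Proof}\label{sec:strat}

\subsection{Results for Independent Clauses}

We begin with the saddle points of $g$. We have
$g'(v)=2(v/\mu-\rho(v))$, where
\[
\rho(v)=\frac{e^v-1}{2e^v-1},\qquad
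\rho'(v)=\frac{e^v}{(2e^v-1)^2}=(1-\rho(v))(1-2\rho(v)).
\]
On $[0,\infty)$ the function $\rho$ is strictly concave and increases to
$\frac12$, and $\rho(v)=v-\frac32v^2+O(v^3)$. So for $\mu>1$ the equation
$v=\mu\rho(v)$ has a unique positive root $v_*$. It increases with $\mu$,
with $v_*\sim\frac23(\mu-1)$ as $\mu\downarrow1$ and $v_*\sim\mu/2$ as
$\mu\to\infty$. Put
\[
\rho_*=\rho(v_*),\qquad
y_*=\frac{\mu}{2e^{v_*}-1}=\mu-2v_*=\frac{v_*}{e^{v_*}-1},\qquad
\kappa=1-(1-\rho_*)y_* .
\]
Then $\kappa=1-\mu\rho'(v_*)$. We shall use the elementary bounds
\begin{equation}\label{elem}
\frac{v_*}{2+v_*}\le1-y_*\le\frac{v_*}2,\qquad\kappa\ge\rho_*,\qquad
\rho(u)\ge\frac u{1+2u}\quad(u\ge0).
\end{equation}
The ratio $(1-y_*)/\kappa$ is positive and continuous in $\mu$. It tends
to $\frac13$ as $\mu\downarrow1$ and to $1$ as $\mu\to\infty$.

We consider sequences $\mu=\mu(n)$ in two regimes, and attach a scale
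$\sigma$ to each.
\begin{itemize}
\item[(W)] \emph{The window:} $n^{1/3}(\mu-1)\to\lambda\in\mathbb R$. Here
$\sigma=(1+|\lambda|)n^{-1/3}$.
\item[(S)] \emph{The supercritical regime:} $n^{1/3}(\mu-1)\to\infty$ and
$\mu=O(\log n)$. Here $\sigma=v_*$.
\end{itemize}

\begin{theorem}\label{mainp}
In regime {\rm(W)}, $P_n(\mu)\to P(\lambda)$. In regime {\rm(S)},
\begin{equation}\label{superp}
P_n(\mu)\sim\sqrt{\frac{1-y_*}\kappa}\;\exp\Big(ng(v_*)+\frac{v_*}2\Big).
\end{equation}
\end{theorem}

From now on $n$ is large. To handle unbounded $\mu$ we adopt the following
convention. The letters $C$ and $c$ denote positive quantities, which may
change from line to line, such that $C$ and $1/c$ are at most
$K(1+\mu)^K$. Here $K$ is a constant, which may depend on $\lambda$ in
regime (W). In both regimes $n^{-1/3}\le\sigma\le C$. Considering
$\mu\le2$ and $\mu>2$ separately, we see that every such $C$ satisfies
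\begin{equation}\label{small}
C/(n\sigma^3)\to0\qquad\text{in regime (S)}.
\end{equation}
We write $\cM=e^{ng(\sigma)+3\sigma/2}$. The central estimate of the paper
is the following.

\begin{theorem}\label{tail}
In both regimes, for all integers $L\ge0$,
\[
\sum_{L<k\le n}|a_kJ_k|\le C(n\sigma^3)^{-1/2}e^{-cL\sigma}\cM .
\]
\end{theorem}

Inside the window we also need the asymptotics of the $a_k$. Write
$a_k=\sum_ra_{k,r}w^r$, where the $a_{k,r}$ do not depend on $w$. Note that
$a_0=1$, and $a_{k,0}=0$ for $k\ge1$.

\begin{lemma}\label{coef}
\noindent i) For fixed $r\ge1$ and $k\to\infty$,
$a_{k,r}=(\beta_r+o(1))\,k^{3r-1}/(3r-1)!$.

\noindent ii) For all $r$, $|\beta_r|\le(3r)!/(4^rr!^2)$.

\noindent iii) For all $w>0$ and all integers $L\ge1$,
\[
\sum_{k\le L}\sum_r|a_{k,r}|w^r\le\exp\big(3L(\sqrt{Lw}+Lw)\big).
\]
\end{lemma}

\subsection{Heuristics}

The following picture is not used in the proofs. Near the critical point,
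put $v=sn^{-1/3}$. Then $ng(v)\approx s^3-\lambda s^2$ and
$1-Y(v)\approx(2s-\lambda)n^{-1/3}$. Cycles contribute the factor
$\sqrt{1-Y}$, and components of total excess $r$ contribute about
$\beta_rw^r(1-Y)^{-3r}$. Since $w\approx1/(2n)$, every $r$ contributes at
the same order, and we are led to \eqref{defP}. Above the window the saddle
point moves to $s=2\lambda/3$, where $s^3-\lambda s^2=-4\lambda^3/27$.
There $w(1-Y)^{-3}$ is small, so only the term $r=0$ should survive.

\section{Probability of Satisfiability}\label{sec:sat}

In this section we deduce Theorem~\ref{mainp} from Theorem~\ref{tail} and
Lemma~\ref{coef}. We first bound the integrand in \eqref{defJ}.

\begin{lemma}\label{line}
In both regimes, the following hold for $v=u+i\theta$ with $u\ge\sigma$.

\noindent i) $|Y(v)|\le Y(u)\le1$, $|Y'(v)|\le2$, and
$|1-Y(v)|\le C(u+|\theta|)$.

\noindent ii) $|e^{ng(v)}|\le e^{ng(u)}
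\exp\big(-(1-\mu\rho'(u))\theta^2/(2\omega)\big)$, and
$1-\mu\rho'(u)\ge\rho(u)$.

\noindent iii) $R_k(y)=\gamma(y)+O(\sqrt{k/n}+n^{-1/4})$, uniformly for
$|y|\le1$ and $0\le k\le n$.
\end{lemma}

\begin{proof}
i) We claim that $0\le1-Y(\sigma)\le C\sigma$. In (W) this holds because
$2nw=1+(\lambda+o(1))n^{-1/3}$. In (S) we have $Y(\sigma)=y_*w/\omega$,
where $1\le w/\omega\le1+O(\omega)$ and $\omega=o(\sigma)$, so the claim
follows from \eqref{elem}. The rest follows from $|2e^v-1|\ge2e^u-1$ and
$Y'(v)=-2Y(v)/(2-e^{-v})$.

ii) We have
\[
|2e^v-1|^2=(2e^u-1)^2+4e^u(1-\cos\theta)\le(2e^u-1)^2e^{2\rho'(u)\theta^2},
\]
which gives the first bound. For the second, $\mu\le2nw$ implies
$\mu\rho'(u)\le Y(u)(1-\rho(u))\le1-\rho(u)$.

iii) For $j\ge1$ we have $\gamma_j=O(j^{-3/2})$ and
\[
0\le1-(n-k)_j/n^j\le\min\{1,jk/n\}+\min\{1,j^2/n\}.
\]
Multiply these bounds and sum over $j$.
\end{proof}

Next we examine the limit. For $\xi\ge0$ and $b\ge1+|\lambda|$, let
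\[
J(\xi)=\frac1{i\sqrt\pi}\int_{b-i\infty}^{b+i\infty}
\sqrt{2s-\lambda}\;e^{s^3-\lambda s^2-\xi(2s-\lambda)}\,ds .
\]

\begin{lemma}\label{limit}
The series \eqref{defP} defines an entire function, and
\begin{equation}\label{PJ}
P(\lambda)=J(0)+\sum_{r\ge1}\frac{\beta_r}{2^r}
\int_0^\infty\frac{\xi^{3r-1}}{(3r-1)!}J(\xi)\,d\xi .
\end{equation}
With $\beta_r$ and $J$ replaced by their absolute values, the $r$th term is
at most $(27/64)^re^{O(r^{2/3})}$, uniformly for bounded
$\lambda\in\mathbb C$.
\end{lemma}

\begin{proof}
Let $|\lambda|\le\Lambda$, $b\ge1+\Lambda$ and $s=b+it$. Then
$|e^{s^3-\lambda s^2}|\le e^{b^3+\Lambda b^2-t^2}$ and
$\Re(2s-\lambda)\ge2b-\Lambda$. So the integrals are analytic in $\lambda$
and independent of $b$, and
$|J(\xi)|\le\exp(b^3+O(b^2)-\xi(2b-\Lambda))$. By Fubini's theorem,
\eqref{defP} and \eqref{PJ} agree term by term. Taking
$b=r^{1/3}+1+\Lambda$ and using Lemma~\ref{coef}(ii), we bound the $r$th
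term by
\[
\frac{(3r)!}{8^rr!^2}\,\frac{e^{r+O(r^{2/3})}}{(8r)^r}
=\Big(\frac{27}{64}\Big)^re^{O(r^{2/3})}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainp} in the window]
Take $u=\sigma$ in \eqref{defJ}, substitute $v=sn^{-1/3}$, and suppose that
$kn^{-1/3}\to\xi$. Since $g(v)=(1/\mu-1)v^2+v^3+O(v^4)$, for fixed $s$ we
have
\[
ng(v)\to s^3-\lambda s^2,\qquad n^{1/3}(1-Y(v))\to2s-\lambda .
\]
Hence $Y(v)^k\to e^{-\xi(2s-\lambda)}$, and by Lemma~\ref{line}(iii),
$n^{1/6}R_k(Y(v))\to e^{1/2}\sqrt{2s-\lambda}$. Also $(n)_k/n^k\to1$ and
$dv/\sqrt{2\pi\omega}=n^{1/6}ds/\sqrt{\pi\mu}$. By Lemma~\ref{line}, the
rescaled integrand is $O((1+|t|^{1/2})e^{-ct^2})$, where $t$ is the
imaginary part of $s$. Therefore $J_k\to e^{1/2}J(\xi)$. As $J$ is
continuous, it follows that for fixed $T$,
\[
J_k=e^{1/2}J(kn^{-1/3})+o(1)\qquad\text{uniformly for }k\le Tn^{1/3}.
\]
Lemma~\ref{coef}(iii), applied with $2w$ in place of $w$, shows that
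$w^r\sum_{k\le Tn^{1/3}}|a_{k,r}|$ is $O(2^{-r})$, with a constant
depending on $T$. So we may pass to the limit one $r$ at a time. By
Lemma~\ref{coef}(i) and $w\sim1/(2n)$,
\[
e^{-1/2}\sum_{k\le Tn^{1/3}}a_kJ_k\ \longrightarrow\
J(0)+\sum_{r\ge1}\frac{\beta_r}{2^r}\int_0^T\frac{\xi^{3r-1}}{(3r-1)!}J(\xi)\,d\xi .
\]
Since $\cM=O(1)$, Theorem~\ref{tail} bounds the sum over $k>Tn^{1/3}$ by
$Ce^{-cT}$. The prefactor in Lemma~\ref{exact} tends to $e^{-1/2}$. Letting
$T\to\infty$ and using Lemma~\ref{limit}, we obtain
$P_n(\mu)\to P(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainp} in the supercritical regime]
By Theorem~\ref{tail} with $L=0$, together with \eqref{small}, the terms
with $k\ge1$ sum to $o(\cM)$. In $J_0$ take $u=v_*$, and put
$v=v_*+i\theta$ with $\theta=t\sqrt{\omega/\kappa}$. Then
\[
J_0=\frac{\cM\gamma(y_*)}{\sqrt{2\pi\kappa}}\int_{-\infty}^\infty
e^{n(g(v)-g(v_*))+3i\theta/2}\,\frac{R_0(Y(v))}{\gamma(y_*)}\,dt .
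\]
By \eqref{elem}, $|\theta|\le C|t|(n\sigma)^{-1/2}$ and
$c\sigma\le1-y_*\le1$. So by \eqref{small}, uniformly in $t$,
\[
n|\theta|^3=o(|t|^3),\qquad
|Y(v)-y_*|\le2|\theta|+O(\omega)=o\big((1+|t|)(1-y_*)\big).
\]
Also $n^{-1/4}=o(\sqrt{1-y_*})$. Now $g'(v_*)=0$ and
$ng''(v_*)=\kappa/\omega$, while $g'''=-2\rho''$ is bounded on $\Re v\ge0$.
Hence the integrand tends to $e^{-t^2/2}$ for each $t$. By
Lemma~\ref{line} it is $O((1+|t|^{1/2})e^{-t^2/2})$. Therefore
\[
J_0\sim\cM\,e^{y_*/2}\sqrt{(1-y_*)/\kappa},
\]
which is at least a constant multiple of $\cM$. The prefactor in
Lemma~\ref{exact} is asymptotic to $e^{-\mu/2}$, and $3v_*+y_*-\mu=v_*$.
This gives \eqref{superp}.
\end{proof}

\section{Machinery from Digraph Enumeration}\label{sec:mach}

Here we prove Lemma~\ref{coef}. We start with a bound that is valid for
digraphs of every size and excess. Let
\[
d_k=[y^k]\exp\Big(\sum_{r\ge1}w^rW_r(y)\Big),\qquad D_k=d_0+\dots+d_k .
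\]
Then $D_0=1$ and $|a_k|\le\sum_r|a_{k,r}|w^r\le d_k$. We shall use the
function
\[
\chi(x)=\frac{e^x-1}x=\int_0^1e^{xt}\,dt .
\]
On $[0,\infty)$ it is log-convex, with $\frac12\le(\log\chi)'\le1$ and
$e^x/(1+x)\le\chi(x)\le e^x$.

\begin{lemma}\label{Dk}
Let $w>0$, $\omega=\log(1+w)$ and $k\ge1$, and let $x>0$ solve
$x(1-e^{-x})=k\omega$. Then $\sqrt{k\omega}\le x\le\sqrt{k\omega}+k\omega$,
and
\[
D_k\le(1+x)\Big(\frac e{kw}\Big)^k(e^x-1)^{2k}e^{-x^2/\omega}\le e^{3kx}.
\]
\end{lemma}

\begin{proof}
Put $\tau=x^2/(k\omega)=e^x/\chi(x)$. Then $1\le\tau\le1+x$, which gives
the bounds on $x$.

The series $\sum D_ky^k$ is $\sum d_ky^k$ times $1/(1-y)$. So $k!\,w^kD_k$
is the weight of those digraphs on $k$ vertices that are disjoint unions of
directed cycles, now including loops, and strongly connected digraphs of
positive excess. Their adjacency matrices have no zero row or column. By
inclusion-exclusion, the weight of all 0-1 matrices with this property is
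\[
\sum_{j,\ell}(-1)^{j+\ell}\binom kj\binom k\ell e^{\omega j\ell}
=E|e^\zeta-1|^{2k},
\]
where $\zeta$ is a rotation-invariant complex Gaussian with
$E|\zeta|^2=\omega$. Let
\[
\varphi(t)=2\log\chi(\sqrt t)
=\sqrt t+2\sum_{j\ge1}\log\Big(1+\frac t{4\pi^2j^2}\Big).
\]
This function is concave, and
$k\omega\varphi'(x^2)=k\omega\big(\frac1{x(1-e^{-x})}-\frac1{x^2}\big)=1-1/\tau$.
We have $|e^\zeta-1|\le|\zeta|\chi(|\zeta|)$, and $|\zeta|^2/\omega$ is a
standard exponential variable. Bounding $\varphi$ by its tangent at $x^2$,
we get
\[
k!\,w^kD_k\le\int_0^\infty(\omega t)^ke^{k\varphi(\omega t)-t}\,dt
\le\omega^k\chi(x)^{2k}e^{k(1-\tau)}\int_0^\infty t^ke^{-t/\tau}\,dt .
\]
Thus $D_k\le(1+x)(\omega/w)^k\chi(x)^{2k}(\tau e^{1-\tau})^k$, which is
the first bound. This expression is at most $(1+x)e^{2kx}\le e^{3kx}$.
\end{proof}

A \emph{fork} is a vertex with one in-stub and two out-stubs, and a
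\emph{join} is a vertex with two in-stubs and one out-stub. A \emph{cubic
configuration} of order $r$ consists of $r$ labelled forks, $r$ labelled
joins, and a bijection from the $3r$ out-stubs to the $3r$ in-stubs. We
give it the weight $1/(4^rr!^2)$. Let $s_r$ be the total weight of the
strongly connected configurations of order $r$. These constants,
$\frac12,\frac{17}8,\frac{275}{12},\dots$, are classical; see \cite{Wri77}
and \cite[\S29]{JKLP93}. In Appendix~\ref{app:rec} we verify that
\begin{equation}\label{eta}
\sum_{r\ge0}\eta_rX^r=\exp\Big(-\sum_{r\ge1}s_rX^r\Big).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{coef}]
i) We use Wright's reduction \cite{Wri77}. In a strongly connected digraph
of excess $r\ge1$, suppress all vertices with in-degree and out-degree one.
The result is a strongly connected multidigraph of excess $r$ in which all
total degrees are at least three. It has at most $3r$ arcs, with equality
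exactly when it consists of $r$ forks and $r$ joins.

The original digraphs are recovered by subdividing arcs. A class of $\ell$
parallel arcs has generating function
$(y^\ell+\ell y^{\ell-1}(1-y))/(\ell!(1-y)^\ell)$, and a class of $\ell$
loops has generating function $y^\ell/(\ell!(1-y)^\ell)$. A cubic
multidigraph on given forks and joins arises from $4^r/\prod\ell!$
configurations, where the product is over its classes. Hence $W_r$ is
rational, its only pole is at $1$, and $W_r(y)\sim s_r(1-y)^{-3r}$ there.

It follows that $\sum_ka_{k,r}y^k$ is rational with no pole other than $1$.
By \eqref{eta}, it equals $\beta_r(1-y)^{-3r}+O(|1-y|^{1-3r})$ near $1$.
Extracting coefficients gives (i).

ii) By \eqref{eta}, $|\beta_r|\le[X^r]\exp(\sum_js_jX^j)$. This is at most
the total weight $(3r)!/(4^rr!^2)$ of all configurations of order $r$.

iii) The sum is at most $D_L$. Apply Lemma~\ref{Dk} and $\omega\le w$.
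\end{proof}

\section{The Tail of the Expansion}\label{sec:tail}

To prove Theorem~\ref{tail}, we move the line of integration in $J_k$ to
the right as $k$ grows. The following inequality shows that the gain from
doing so beats the growth of $D_k$, at every density.

\begin{lemma}\label{ineq}
Let $\sigma,x>0$ and $u=\sqrt{\sigma^2+2x^2}$. Then
\[
e^{-2u}\big(2e^u-1+2(e^x-1)^2\big)\le
e^{-2\sigma}(2e^\sigma-1)\Big(1-\frac{x^2u}{12(1+u)^3}\Big).
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be $e^{-2\sigma}(2e^\sigma-1)$ minus the left-hand side. Put
$d=u-\sigma$, so that $d(u+\sigma)=2x^2$. Then
\begin{align*}
e^{2u}\Delta&=(e^d-1)\big((e^u-1)+e^d(e^\sigma-1)\big)-2(e^x-1)^2\\
&\ge2x^2\big(\chi(d)\chi(u)-\chi(x)^2\big),
\end{align*}
because $e^d\chi(\sigma)\ge\chi(u)$. Let $b=(u+d)/2\le u$. Log-convexity
gives $\chi(d)\chi(u)\ge\chi(b)^2$. Moreover,
\[
b^2-x^2=\tfrac14(u^2-2du+3d^2)\ge\tfrac16u^2 .
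\]
So $b-x\ge u/12$, and $\chi(x)^2\le e^{-u/12}\chi(b)^2$. Using
$\chi(b)\ge e^b/(1+u)$ and $2b=2u-\sigma$, we find
\[
\Delta\ge\frac{2x^2e^{-\sigma}}{(1+u)^2}\,(1-e^{-u/12})
\ge2e^{-\sigma}\,\frac{x^2u}{12(1+u)^3}.
\]
Since $2e^{-\sigma}\ge e^{-2\sigma}(2e^\sigma-1)$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tail}]
Let $1\le k\le n$, let $x$ be as in Lemma~\ref{Dk}, and integrate
\eqref{defJ} along the line $u=\sqrt{\sigma^2+2x^2}$. Since
$k\omega\le\mu/2$, we have $c\sqrt{k/n}\le x\le C\sqrt{k/n}$ and
$\sigma\le u\le C$. In particular $\rho(u)\ge cu$. By Lemma~\ref{line},
$|J_k|$ is at most $(n)_kn^{-k}Y(u)^ke^{ng(u)+3u/2}$ times
\[
\frac C{\sqrt\omega}\int e^{-cu\theta^2/\omega}
\Big(\sqrt u+\sqrt{|\theta|}+n^{-1/4}+\sqrt{k/n}\Big)d\theta
\le C(1+k\sigma)^{1/2}.
\]
In the last step we used $u\ge\sigma\ge n^{-1/3}$.

Put $t=2(e^x-1)^2/(2e^u-1)$. By Lemma~\ref{Dk},
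\[
D_k\frac{(n)_k}{n^k}Y(u)^k\le(1+x)\,\frac{k!\,e^k}{k^k}\binom nkt^k\,e^{-x^2/\omega}.
\]
The binomial probability $\binom nkt^k(1+t)^{-n}$ is
$O(\sqrt{n/(k(n-k+1))})$ for all $t$, and $k!\,e^k/k^k=O(\sqrt k)$. Also
$\sqrt{n/(n-k+1)}\le2(1+k\sigma)$, since $\sqrt n\le2k\sigma$ when
$k>n/2$. As $u^2/(2\omega)-x^2/\omega=\sigma^2/(2\omega)$, we conclude that
\begin{align*}
D_k|J_k|&\le C(1+k\sigma)^{3/2}e^{3u/2}e^{\sigma^2/(2\omega)}
\Big[e^{-2u}\big(2e^u-1+2(e^x-1)^2\big)\Big]^n\\
&\le C(1+k\sigma)^{3/2}\cM\exp\big(\tfrac32(u-\sigma)-cnx^2u\big),
\end{align*}
by Lemma~\ref{ineq}. Now $u-\sigma\le2x^2/u$, which is $o(cnx^2u)$ because
$nu^2\ge n^{1/3}$. Furthermore $nx^2u\ge ck\sigma$. Hence
\begin{equation}\label{pointwise}
D_k|J_k|\le C\cM e^{-ck\sigma}.
\end{equation}

It remains to sum over $k$. We have $|a_k|\le d_k$ and
$d_k/D_k\le\log(D_k/D_{k-1})$. So by Lemma~\ref{Dk}, for all $s\ge0$,
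\[
\sum_{1\le k\le\min\{s,n\}}\frac{d_k}{D_k}\le Cs^{3/2}n^{-1/2}.
\]
Writing $e^{-ck\sigma}=\int_k^\infty c\sigma e^{-c\sigma s}ds$ in
\eqref{pointwise}, we obtain
\[
\sum_{L<k\le n}|a_kJ_k|\le C\cM n^{-1/2}\int_L^\infty\sigma s^{3/2}e^{-c\sigma s}\,ds
\le C\cM(n\sigma^3)^{-1/2}e^{-cL\sigma/2}.\qedhere
\]
\end{proof}

\appendix

\section{Passage from $F_{n,p}$ to $F_{n,m}$}\label{app:m}

Inside the window, monotonicity suffices to pass between the two models.
Far above it they have different asymptotics, and we need a local limit
theorem. Let $M$ be the number of clauses of $F_{n,p}$, and let $Q$ be the
law of $F_{n,p}$ conditioned on being satisfiable. Then
\begin{equation}\label{bayes}
\Pr(F_{n,m}\isSAT)=P_n(\mu)\,\frac{Q(M=m)}{\Pr(M=m)} .
\end{equation}

For $\mu>1$ put $f(\mu)=g(v_*)$. Differentiation gives
\[
\frac{dv_*}{d\mu}=\frac{\rho_*}\kappa\le1,\qquad f'(\mu)=-\rho_*^2,\qquad
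\mu f''(\mu)=-\frac{2\rho_*^2(1-\kappa)}\kappa .
\]
The function $\mu f''(\mu)$ tends to $0$ at both ends of $(1,\infty)$, so
it is uniformly continuous. Let
\begin{equation}\label{V}
V=\frac d{d\mu}\big[\mu(1-\rho_*^2)\big]=1-\rho_*^2+\mu f''(\mu)
=\frac{(1-\rho_*)\big(1+\rho_*-(1+\rho_*^2)y_*\big)}\kappa .
\end{equation}
This is positive, since $y_*<1$, and it has limits $1$ and $\frac34$ at the
two ends. So $V=\Theta(1)$, and $\mu\mapsto\mu(1-\rho_*^2)$ is an increasing
bijection of $(1,\infty)$. The solutions of \eqref{defrho} are exactly the
triples $(\rho_*,v_*,y_*)$ with $\alpha=\mu(1-\rho_*^2)$. In particular,
\eqref{defrho} has a unique solution.

The next lemma finds a binomial summand in $M$. This is a standard route to
local limit theorems; see \cite{McD79}.

\begin{lemma}\label{smooth}
In regime {\rm(S)}, suppose that $\mu$ is bounded or tends to infinity.
Then there is a constant $c_0>0$ such that, uniformly for $|\phi|\le\pi$,
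\[
|E_Qe^{i\phi M}|\le\exp(-c_0n\mu\phi^2)+O(1/n).
\]
\end{lemma}

\begin{proof}
To each satisfiable $F$ we shall attach a strictly distinct set $B$ of
literals with two properties. First, adding or deleting clauses with both
literals in $B$ preserves both satisfiability and $B$. Second,
$Q(|B|<c_1n)=O(1/n)$ for some constant $c_1>0$. By the first property,
given $B$ and all other clauses, the number of clauses inside $B$ is
binomial with parameters $\binom{|B|}2$ and $p$. Its characteristic function
has modulus at most $\exp(-\binom{|B|}2p(1-p)(1-\cos\phi))$. The lemma then
follows from the second property.

If $\mu$ is bounded, let $B$ consist of the unnegated literals whose
negations do not occur in $F$. The first property is clear. Under $\Pr$,
the size of $B$ has mean at least $ne^{-\mu}$ and variance $O(n)$. Both
$|B|$ and satisfiability are decreasing in $F$. So by the inequalities of
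Harris \cite{Har60} and Chebyshev,
\[
Q(|B|<ne^{-\mu}/2)\le\Pr(|B|<ne^{-\mu}/2)=O(1/n).
\]

If $\mu\to\infty$, fix a set $H$ of $\lfloor n/2\rfloor$ variables. Obtain
$F'$ from $F$ by deleting the clauses with both variables in $H$. Let $B$
consist of the literals on $H$ that are true in every satisfying assignment
of $F'$. Again the first property is clear. Let $\Pr_1$ be the law of
$F_{n,p}$ conditioned on being satisfied by the all-true assignment. A union
bound over assignments, together with $P_n(\mu)\ge(1-p)^{\binom n2}$, gives
\[
Q(|B|<n/4)\le2^n\,\Pr_1(|B|<n/4).
\]

Under $\Pr_1$, the arcs $x\to x'$ and the clauses $x\vee x'$ between
unnegated literals are present independently with probability $p$. Let
$h=\lceil n/20\rceil$. Except with probability
$2\cdot4^ne^{-\omega h^2}\le e^{-n}$, any two disjoint sets $U,U'$ of $h$
variables are joined both by an arc from $U$ to $U'$ and by a clause
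$x\vee x'$. Assume this holds. Then the digraph on the unnegated literals
outside $H$ has a strong component $X$ with $|X|\ge2h$. Otherwise, some
initial segment of a topological order of its components would have between
$h$ and $3h$ vertices, and would receive no arc from the remaining
$n/2-3h\ge h$ or more vertices. Since $X$ contains a clause $x\vee x'$, the
formula $F'$ forces all of $X$ to be true. All but at most $h$ variables of
$H$ receive an arc from $X$, so $|B|\ge n/4$. Thus
$Q(|B|<n/4)\le(2/e)^n$.
\end{proof}

\begin{lemma}\label{llt}
In regime {\rm(S)}, if $m=n\mu(1-\rho_*^2)$ is an integer, then
$Q(M=m)\sim(2\pi n\mu V)^{-1/2}$.
\end{lemma}

\begin{proof}
Fix $t\in\mathbb R$ and let $\tau=t/\sqrt{n\mu V}$. Replacing $w$ by
$we^\tau$ replaces $\mu$ by $\mu+\delta$, where
\[
\delta=2n\log\big(1+p(e^\tau-1)\big)=\mu(\tau+\tau^2/2)+o(1/n).
\]
The new sequence is still in regime (S), and the prefactor in
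\eqref{superp} changes by a factor $1+o(1)$. A formula with $M$ clauses has
probability $w^Me^{-(n-1)\mu}$. Therefore
\begin{align*}
\log E_Qe^{\tau(M-m)}
&=(n-1)\delta+\log\frac{P_n(\mu+\delta)}{P_n(\mu)}-\tau m\\
&=n(1-\rho_*^2)\delta+\tfrac12nf''(\mu)\delta^2-\tau m+o(1)=\tfrac12t^2+o(1).
\end{align*}
So under $Q$, $(M-m)/\sqrt{n\mu V}$ converges in law to a standard normal
variable, and its characteristic function converges pointwise. Passing to
subsequences, we may apply Lemma~\ref{smooth}. Since $\sqrt{n\mu}/n\to0$,
Fourier inversion and dominated convergence complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $\lambda_n\to\lambda\in\mathbb R$, and fix $\delta>0$.
For $\mu=1+(\lambda\pm\delta)n^{-1/3}$, the variable $M$ has mean
$n+(\lambda\pm\delta)n^{2/3}+O(1)$ and variance $O(n)$. By monotonicity in
$m$ and Theorem~\ref{mainp},
\[
P(\lambda+\delta)-o(1)\le\Pr(F_{n,m}\isSAT)\le P(\lambda-\delta)+o(1).
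\]
So the probability tends to $P(\lambda)$. By \eqref{old} and monotonicity,
$P$ is positive, $P(\lambda)\to1$ as $\lambda\to-\infty$, and the
probability tends to $1$ if $\lambda_n\to-\infty$. The first line of the
theorem follows by passing to subsequences.

For the second line, choose $\mu$ so that $\alpha=\mu(1-\rho_*^2)$. Then
$\alpha\le\mu\le\frac43\alpha$, so we are in regime (S). We have
\[
\binom Nm\sim\frac{N^m}{m!}\,e^{-\alpha^2/4},\qquad
(Nw)^m\sim(n\mu)^me^{-\alpha+\alpha\mu/4},\qquad\mu-\alpha=\rho_*v_* .
\]
By Stirling's formula,
\[
\Pr(M=m)=\binom Nmw^me^{-(n-1)\mu}
\sim\frac{(1-\rho_*^2)^{-m}}{\sqrt{2\pi m}}
\exp\Big(-n\rho_*v_*+\rho_*v_*\Big(1+\frac\alpha4\Big)\Big).
\]
Substitute this, \eqref{superp} and Lemma~\ref{llt} into \eqref{bayes}. The
coefficient of $n$ in the exponent is
\[
g(v_*)+\rho_*v_*+\alpha\log(1-\rho_*^2)=-\Psi(\alpha),
\]
since $g(v_*)=\rho_*v_*+\log(1-2\rho_*)-2\log(1-\rho_*)$. The remaining
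factor is
\[
\sqrt{\frac{(1-y_*)(1-\rho_*^2)}{\kappa V}}\;
\exp\Big(\frac{v_*(1-2\rho_*)}2-\frac{\alpha\rho_*v_*}4\Big).
\]
This equals $A(\alpha)$, by \eqref{V} and $v_*(1-2\rho_*)=\rho_*y_*$.

For the third line, let $Z$ be the number of satisfying assignments. The
stated expression is $EZ$. By symmetry, $\Pr(Z\ge1)/EZ$ is the expectation
of $1/Z$ given that a fixed assignment is satisfying. Under this condition,
the formula is a uniform $m$-subset of $3\binom n2$ clauses. An assignment
at distance $d$ from the fixed one violates
$\binom n2-\binom{n-d}2\ge d(n-1)/2$ of these. So the expected number of
other solutions is at most $\sum_{d\ge1}\binom nde^{-md/(3n)}$, which is
$o(1)$ for $m\ge4n\log n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The function $P$ is entire by Lemma~\ref{limit}, and nonincreasing on
$\mathbb R$ by Theorem~\ref{main}. Given $\lambda^{(j)}\to\infty$, choose
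$n_j\ge(\lambda^{(j)})^{20}$ so large that the probability of
satisfiability at $m_j=\lfloor n_j+\lambda^{(j)}n_j^{2/3}\rfloor$ is within
a factor $1+1/j$ of $P(\lambda^{(j)})$. Then \eqref{barely} gives the
asymptotics of $P$ at $+\infty$. Being analytic, monotone and nonconstant,
$P$ is strictly decreasing, and the statement about $P^{-1}(\delta)$
follows. Finally, \eqref{P0} follows from \eqref{defP} and Hankel's formula
in the form
\[
\frac1{2\pi i}\int_{b-i\infty}^{b+i\infty}s^{1/2-3r}e^{s^3}\,ds
=\frac1{3\,\Gamma(r+\frac12)} .\qedhere
\]
\end{proof}

\section{Proof of Equation \eqref{eta}}\label{app:rec}

Let $\eta_r'$ be the coefficient of $X^r$ on the right of \eqref{eta}. We
show that these numbers satisfy \eqref{rec}, which determines them. We use
the usual inclusion-exclusion over source components, as in
\cite{DPRRW24}. In a cubic configuration of order $R\ge1$, mark an arbitrary
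set of source components, with a factor $-1$ for each. Since there is at
least one source component, the total signed weight is zero.

We now compute this weight by building the marked part first. Every vertex
has an entering arc, so every source component contains a cycle. Hence all
stubs of a source component are matched inside it, except that some of its
forks send one arc outside. Call these forks \emph{exits}. The component is
either a directed cycle of exits, or a strongly connected cubic
configuration with exits inserted along its arcs. The weight $\frac12$ of an
exit is cancelled by the choice of its leaving stub. If $X$ counts joins and
$t$ counts exits, the signed generating function of the marked part is
therefore
\[
\exp\Big(-\log\frac1{1-t}-\sum_{r\ge1}\frac{s_rX^r}{(1-t)^{3r}}\Big)
=\sum_{r\ge0}\eta_r'X^r(1-t)^{1-3r}.
\]
Suppose that the marked part has $r$ joins and $k$ exits, and hence $r+k$
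forks. The unmarked part then has $j=R-r$ joins and $j-k$ forks. Its $3j-k$
in-stubs may be matched in any way with the remaining out-stubs, which gives
the weight $(3j-k)!/(j!\,(j-k)!\,2^{2j-k})$. Summing over $r$ and $k$ yields
\eqref{rec}.\qed

\end{document}
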